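\documentclass[11pt]{article}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,times,titlesec,hyperref}

\titleformat{\section}{\filcenter\bfseries\large}{\thesection.}{0.2cm}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.15cm}{}[.]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Arg}{Arg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\LARGE A complete classification of Serrin ring domains}
\end{center}
\begin{center}
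Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small
\noindent{\bf Abstract.}
We determine all smooth, bounded, doubly connected domains $\Omega\subset\R^2$ on which $\Delta u+2=0$ has a solution with locally constant Dirichlet and Neumann data. Up to similarity, they are the radial annuli and the dihedral domains that Cerezo, Fern\'andez and Mira constructed from elliptic functions. No assumption is made on the symmetry of $\Omega$, the sign of $u$ or the boundary constants. Those authors proved that every such domain has finite spectral genus with respect to the mKdV hierarchy, and left open whether this genus can exceed one. We show that it cannot, even for immersed rings or for periodic bands with different constants on their two sides. We also prove that the non-radial ring domains with zero Dirichlet data lie on one analytic curve for each order of symmetry.

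\medskip
\noindent\emph{Keywords}: Serrin problem, torsion equation, ring domains, spectral genus, elliptic functions.
}
\end{quote}

\tableofcontents

\section{Introduction and main results}

\subsection{The problem}
By a theorem of Serrin \cite{Se}, balls are the only smooth bounded domains on which the torsion equation has a solution with constant Dirichlet and Neumann data. The situation changes when the constants may depend on the boundary component. The first case to consider is that of a smooth ($C^\infty$), bounded, doubly connected domain $\Omega\subset\R^2$, with exterior boundary curve $\partial_1\Omega$, interior boundary curve $\partial_2\Omega$ and outer unit normal $\nu$. Following \cite{CFM}, we call $\Omega$ a \emph{Serrin ring domain} if
\begin{equation}\label{serrin}
\def\arraystretch{1.7}
\left\{\begin{array}{ll}
\Delta u+2=0 & \text{in }\Omega,\\
u=a_j,\quad \dfrac{\partial u}{\partial\nu}=b_j & \text{on }\partial_j\Omega,\quad j=1,2,
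\end{array}\right.
\end{equation}
has a solution for some $a_j,b_j\in\R$.

Radial annuli have this property, and they are the only examples under various additional hypotheses; see \cite{ABM,Bo,KSV,PP,Rei,Sir,WGS}. Non-radial examples were obtained by local bifurcation by Kamburov and Sciaraffia \cite{KS}, with $b_1=b_2$, and by Agostiniani, Borghini and Mazzieri \cite{ABM}, with $a_1=a_2$.

The global theory was started by Cerezo, Fern\'andez and Mira \cite{CFM}. To state their results we write
\[
S=\{z=x+iy:\ s_1\le x\le s_2\},\qquad \Gamma_j=\{x=s_j\},\qquad \ell=s_2-s_1 .
\]
A \emph{developing map} of $\Omega$ is an $iT$-periodic holomorphic map $g:S\to\overline\Omega$ that induces a diffeomorphism $S/iT\Z\to\overline\Omega$ with $g(\Gamma_j)=\partial_j\Omega$. Throughout, \emph{holomorphic on $S$} means smooth on $S$ and holomorphic in its interior. We always denote
\begin{equation}\label{omeeta}
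\omega:=\log|g'|,\qquad \eta:=\frac{g''}{2g'}=\frac12(\omega_x-i\omega_y).
\end{equation}

\begin{theorem}[{\cite[Theorems 1.2 and 1.5]{CFM}}]\label{th:cfm}
\mbox{}
\begin{enumerate}
\item For each $n\ge2$ there is a real analytic family of Serrin ring domains $\Omega^n_{(s,\tau)}$, parametrized by a region $\mathcal W_0^n=\{0<\tau<1,\ \mathfrak h_0(\tau)<s<\mathfrak h_1(\tau)\}$. They are given by elliptic functions, their symmetry group is dihedral of order $2n$, and no two of them are similar.
\item If $\Omega$ is a Serrin ring domain, then $\eta$ solves a stationary equation of the mKdV hierarchy, of some order $2\mathfrak m$, with real coefficients.
\end{enumerate}
\end{theorem}

The least possible $\mathfrak m$ is the \emph{spectral genus} of $\Omega$. It is $0$ for radial annuli and $1$ for the domains in item (1). Item (2) gives no bound on $\mathfrak m$, and the existence of domains with $\mathfrak m>1$ is left open in \cite[Section 1.5]{CFM}.

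\subsection{The classification theorem}
Our main result says that there are no further examples.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^2$ be a Serrin ring domain. Then either $\Omega$ is a radial annulus, or it is similar to $\Omega^n_{(s,\tau)}$ for some $n\ge2$ and $(s,\tau)\in\mathcal W_0^n$. In the second case $\Omega$ determines $u$ up to an additive constant, and $b_1,b_2<0$.
\end{theorem}

Thus the similarity classes of non-radial Serrin ring domains are in bijection with the disjoint union of the regions $\mathcal W_0^n$, $n\geq 2$. In particular, every Serrin ring domain has at least two lines of symmetry.

The special case $u=0$ on $\partial\Omega$ was proposed in \cite[Section 11]{CFM} as a counterpart of the Lawson conjecture, which was proved by Brendle \cite{B}; compare also the uniqueness of the critical catenoid \cite{PZ}. The question there is whether all such domains belong to the branches that issue from the examples of \cite{ABM}. The domains $\Omega^n_{(s,\tau)}$ are defined, as immersed domains, on a parameter region larger than $\mathcal W^n_0$ (see Section \ref{sec:family}). In that region there is just one branch for each $n$.

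\begin{corollary}\label{cor:dir}
For every $n\ge2$ and $\tau\in(0,1)$ there is exactly one value $s=\mathfrak z_n(\tau)$ for which the immersed domain $\Omega^n_{(s,\tau)}$ has $a_1=a_2$, and $\mathfrak z_n$ is real analytic. Every non-radial Serrin ring domain with $u=0$ on $\partial\Omega$ is similar to one of the domains $\Omega^n_{(\mathfrak z_n(\tau),\tau)}$.
\end{corollary}

\subsection{The bound on the spectral genus}
The central step towards Theorem \ref{th:main} uses neither embeddedness nor periodicity. We formulate it for the following objects, in which $G$ plays the role of $\nabla u$.

\begin{definition}\label{def:strip}
A \emph{Serrin strip} is a pair of holomorphic functions $g,f$ on $S$ such that:
\begin{enumerate}
\item $f'g'=2q$ for a constant $q\in\R\setminus\{0\}$;
\item $G:=\bar f-g$ satisfies $G=d_j\,g'/|g'|$ on $\Gamma_j$, for constants $d_1,d_2\in\R$;
\item $\omega$, $\eta$ and $\eta'$ are bounded on $S$.
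\end{enumerate}
\end{definition}

\begin{theorem}\label{th:genus}
Every Serrin strip has spectral genus at most one. That is, there exist $a_0,c_0\in\R$ such that
\begin{equation}\label{mkdv}
\eta''-2\eta^3=a_0+c_0\,\eta .
\end{equation}
\end{theorem}

This applies to immersed Serrin ring domains with $q\neq0$. It also applies to periodic bands that carry a periodic solution of \eqref{serrin}, with arbitrary constants on each side. The bound is sharp by Theorem \ref{th:cfm}.

The closest earlier result is due to Hauswirth and Mira \cite{HM}. They proved that every unbounded band on which $u>0$ and $u$ has the \emph{same} constant Cauchy data on both sides belongs to the unduloidal family of \cite{CFM}. They too show that $\mathfrak m\le1$. Their proof starts from the reflection symmetry of such bands, which comes from moving planes \cite{RS}. It then produces a second symmetry by an isospectral deformation, and uses it to bound the number of roots of the spectral polynomial. For \eqref{serrin} no symmetry is available in advance, and in our argument the symmetries appear only at the end.

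\subsection{Idea of the proof}
We consider a linear $2\times2$ system on $S$ with a spectral parameter $\lambda$. Each boundary line gives a Hermitian form on its space of solutions. The failure of the two forms to be proportional is measured by a matrix $X$ that is entire in $\lambda$. For $\lambda$ very negative, the null directions of the two forms are two intersecting circles in $\C P^1$, and $X$ vanishes when the angle between them is a multiple of $\pi$. The maximum principle lets us follow this angle along the negative axis without losing track of multiples of $\pi$. This yields almost as many zeros of $X$ as its growth allows. After dividing them out we are left with a polynomial of very low degree, and its coefficients give \eqref{mkdv}.

Several ingredients have precedents. The boundary forms and $X$ are versions of Sklyanin's $K$-matrices and double-row monodromy \cite{Sk}. That formalism was applied to constant mean curvature annuli by Kilian and Smith \cite{KSm}; see also \cite{Ki}. For one special value of $\lambda$, our linear system appears in the study of analytic content, see \cite{ABKT}. The polynomial we obtain is a polynomial Killing field in the sense of \cite{BFPP}. Dividing an entire function by its known zeros to get an equation for the potential is in the spirit of Hochstadt's work on Hill's equation \cite{Ho}. The new step is the count of zeros in Section \ref{sec:zeros}.

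\subsection{Organization of the paper}
Section \ref{sec:forms} introduces $X$ and estimates its growth. Section \ref{sec:zeros} locates its zeros, and Section \ref{sec:genus} proves Theorem \ref{th:genus}. These three sections use only standard analysis. Theorem \ref{th:main} is proved in Section \ref{sec:class} and Corollary \ref{cor:dir} in Section \ref{sec:dir}. For them we need the construction of the domains $\Omega^n_{(s,\tau)}$, which is recalled in Section \ref{sec:family}. Item (2) of Theorem \ref{th:cfm} is not used. Section \ref{sec:final} lists some remaining questions.

\section{Serrin strips and their boundary forms}\label{sec:forms}

In this section we rewrite the boundary conditions as conservation laws for a linear system.

\subsection{From ring domains to Serrin strips}
Along a vertical line we have $\partial_y\arg g'=\omega_x$. So, if $f,g$ are holomorphic and satisfy condition (2) of Definition \ref{def:strip}, we may differentiate that condition in $y$ and multiply by $i\overline{g'}$ to get
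\begin{equation}\label{diffbc}
\overline{f'g'}+e^{2\omega}=-d_j\,\omega_x\,e^{\omega}\qquad\text{on }\Gamma_j .
\end{equation}

\begin{lemma}\label{lem:ring}
Let $\Omega$ be a non-radial Serrin ring domain with developing map $g$. Then there is $f$ such that $(g,f)$ is a Serrin strip, with $d_1=-b_1$ and $d_2=b_2$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the complex coordinate of $\R^2$. Since $u_{\zeta\bar\zeta}=-1/2$, the function $f:=(2u_\zeta+\bar\zeta)\circ g$ is holomorphic, and $G=(\nabla u)\circ g$. Hence condition (2) follows from \eqref{serrin}. By \eqref{diffbc}, the periodic holomorphic function $f'g'$ is real on $\partial S$, so it is a real constant $2q$. If $q=0$, then $f$ is constant, and condition (2) says that $\partial\Omega$ consists of two circles centered at $\bar f$. Thus $q\ne0$. Condition (3) holds by periodicity.
\end{proof}

The constant $q$ is the Hopf differential of \cite{CFM}. The same construction of $f$ and $q$ applies to immersed rings and to periodic bands, because it only needs $g'$ and $G$ to be periodic.

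From now until the end of Section \ref{sec:genus}, $(g,f)$ is an arbitrary Serrin strip. By \eqref{diffbc},
\begin{equation}\label{bc}
d_j\,\omega_x=-2q\,e^{-\omega}-e^{\omega}\qquad\text{on }\Gamma_j .
\end{equation}

\begin{lemma}\label{lem:signs}
We have $(d_1,d_2)\neq(0,0)$. If $q>0$, then $d_1d_2>0$.
\end{lemma}

\begin{proof}
The harmonic function $G$ is bounded, since it is bounded on $\partial S$ and $G_x=\overline{f'}-g'$ is bounded. If $d_1=d_2=0$, then $G\equiv0$. So $g=\bar f$ is constant, which is absurd.

If $q>0$, then \eqref{bc} gives $d_j\omega_x\le-2\sqrt{2q}$ on $\Gamma_j$. On the other hand, $\omega$ is harmonic with bounded gradient, so $\int_{-R}^R\big(\omega_x(s_2,y)-\omega_x(s_1,y)\big)dy$ stays bounded as $R\to\infty$. Hence $d_1,d_2$ are non-zero and have the same sign.
\end{proof}

\subsection{The boundary forms}
For $\lambda\in\C$, consider the system
\begin{equation}\label{lin}
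Y'=UY,\qquad Y=\begin{pmatrix}A\\ B\end{pmatrix},\qquad U=\begin{pmatrix}0&g'\\ \lambda/g'&0\end{pmatrix}.
\end{equation}
Let $\Phi(w,z)=\Phi(w,z;\lambda)$ be its transfer matrix, so that $Y(w)=\Phi(w,z)Y(z)$. It is entire in $\lambda$ and has determinant $1$. For a matrix function of $\lambda$ we write $N^\dagger(\lambda):=N(\bar\lambda)^*$, where $*$ is the conjugate transpose. Define
\[
K:=\begin{pmatrix}\lambda&\lambda G\\ \lambda\bar G&-2q\end{pmatrix}=K^\dagger,
\qquad\text{so that}\qquad
KU=\begin{pmatrix}\lambda^2G/g'&\lambda g'\\ -\lambda f'&\lambda\bar Gg'\end{pmatrix}.
\]
From $G_x=\overline{f'}-g'$ and $G_y=-i(\overline{f'}+g')$ we obtain
\begin{align}
K_x+KU+U^\dagger K&=2\diag\big(\lambda^2\re(G/g'),\ \lambda\re(\bar Gg')\big),\label{Kx}\\
K_y+i(KU-U^\dagger K)&=-2\diag\big(\lambda^2\im(G/g'),\ \lambda\im(\bar Gg')\big).\label{Ky}
\end{align}
On $\Gamma_j$ we have $G/g'=d_je^{-\omega}$ and $\bar Gg'=d_je^{\omega}$, so the right side of \eqref{Ky} vanishes there. Therefore
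\[
H_j(z,\lambda):=\Phi(w,z)^\dagger\,K(w)\,\Phi(w,z),\qquad w\in\Gamma_j,
\]
does not depend on the point $w\in\Gamma_j$. For real $\lambda$ it is the matrix of the Hermitian form $Y\mapsto Y^*KY|_{\Gamma_j}$ on the solutions of \eqref{lin}, expressed in terms of $Y(z)$. Note that $H_j=K$ on $\Gamma_j$.

Let $\adj$ denote the adjugate, and let $N^0$ be the traceless part of a matrix $N$. We define
\begin{equation}\label{defX}
M:=\adj(H_1)\,H_2,\qquad X:=\lambda^{-2}M^0 .
\end{equation}

\begin{proposition}\label{pro:X}
The matrix $X(z,\lambda)$ has the following properties.
\begin{enumerate}
\item It is entire in $\lambda$, and $X_{21}(z,0)=0$.
\item $X(w)=\Phi(w,z)X(z)\Phi(w,z)^{-1}$. In particular $X'=[U,X]$, and the zeros of $X(z,\cdot)$ and their orders do not depend on $z$.
\item For $\lambda\in\R$, the matrix $KX$ is Hermitian on $\Gamma_1\cup\Gamma_2$.
\item Write $\lambda=k^2$. There is a constant $C$ such that, for $z\in S$ and $|k|\ge1$,
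\begin{equation}\label{growth}
|X_{11}|+|k|\,|X_{12}|+|k|^{-1}|X_{21}|\le C\,e^{2\ell|\re k|}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) At $\lambda=0$ the matrix $\Phi$ is upper triangular with unit diagonal, so $\Phi^*\diag(0,1)\Phi=\diag(0,1)$. Hence $H_1(z,0)=\diag(0,-2q)$. For the same reason, integrating \eqref{Kx} along a horizontal segment gives $H_2-H_1=\lambda\diag(0,c)+O(\lambda^2)$ for some $c\in\R$. Thus
\[
H_2=\Big(1-\frac{c\lambda}{2q}\Big)H_1+\lambda^2N
\]
with $N$ entire, and $X=(\adj(H_1)N)^0$. The second row of $\adj H_1(z,0)$ vanishes, so $X_{21}(z,0)=0$.

(2) This follows from $H_j(z)=\Phi(w,z)^\dagger H_j(w)\Phi(w,z)$ and $\det\Phi=1$.

(3) For real $\lambda$, the matrices $H_1M=\det(H_1)H_2$ and $H_2M=H_2\adj(H_1)H_2$ are Hermitian. The trace of $M$ is real, because $M$ is a product of two Hermitian matrices. So $H_1X$ and $H_2X$ are Hermitian.

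(4) If $Y$ solves \eqref{lin}, the functions $N_\pm:=A\pm g'B/k$ satisfy
\[
N_\pm'=\pm kN_\pm\pm\eta\,(N_+-N_-).
\]
Let $\Lambda:=\diag(1,k)$, $z=x+iy$ and $w=s_j+iy$. Since $\omega$ and $\eta$ are bounded, Gronwall's inequality gives $\|\Lambda^{-1}\Phi(w,z)\Lambda\|\le Ce^{|x-s_j||\re k|}$. Replacing $k$ by $\bar k$ and taking adjoints, we get the same bound for $\Lambda\Phi(w,z)^\dagger\Lambda^{-1}$. Also $\|\Lambda K\Lambda\|\le C|k|^3$ on $\Gamma_j$. Hence
\[
\|\Lambda H_j\Lambda\|\le C|k|^3e^{2|x-s_j||\re k|}.
\]
Now $\Lambda^{-1}X\Lambda$ is the traceless part of $k^{-6}\adj(\Lambda H_1\Lambda)\,\Lambda H_2\Lambda$, and $|x-s_1|+|x-s_2|=\ell$. This gives \eqref{growth}.
\end{proof}

\section{Counting zeros on the negative axis}\label{sec:zeros}

This section is devoted to the following result.

\begin{proposition}\label{pro:zeros}
$X$ is not identically zero. There are distinct positive numbers $\kappa_n$, $n\geq 2$, such that $X(\cdot,-\kappa_n^2)=0$ and, for some constant $C$,
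\begin{equation}\label{kn}
n\pi-C\le 2\ell\kappa_n\le n\pi+\frac Cn .
\end{equation}
\end{proposition}

It is essential that the sequence starts at $n=2$. Each missing term would raise the bound on the spectral genus by one.

\subsection{The angle between the boundary forms}
Put $\lambda_*:=0$ if $q<0$, and $\lambda_*:=\min_j(-2q/d_j^2)<0$ if $q>0$. For real $\lambda<\lambda_*$ the numbers
\[
R_j:=\sqrt{d_j^2+2q/\lambda}
\]
are positive and different from $|d_j|$, and
\begin{equation}\label{form}
Y^*KY=\lambda\big(|A+GB|^2-R_j^2|B|^2\big)\qquad\text{on }\Gamma_j .
\end{equation}
We call a non-zero solution $Y$ of \eqref{lin} \emph{null} if \eqref{form} vanishes for both $j=1,2$. The quotient $r:=A/B$ of a null solution satisfies
\begin{equation}\label{circle}
|r+G|=R_j\qquad\text{on }\Gamma_j .
\end{equation}
We also record that, by \eqref{lin},
\begin{equation}\label{logder}
\frac{B'}{B}=\frac{\lambda r}{g'},\qquad \frac{r'}{r}=\frac{g'}{r}-\frac{\lambda r}{g'} .
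\end{equation}

A \emph{null pair} is a pair of linearly independent null solutions $Y^\pm$ whose components $A^\pm,B^\pm$ have no zeros in $S$. For a null pair, $r^+\neq r^-$ everywhere. So we can define $\varphi_1,\varphi_2\in(0,2\pi)$ and $\theta\in\R$ by
\begin{equation}\label{theta}
e^{i\varphi_j}=\frac{r^++G}{r^-+G}\Big|_{z=s_j},\qquad
\theta:=\im\int_{s_1}^{s_2}\frac{\lambda(r^+-r^-)}{g'}\,dx+\frac{\varphi_2-\varphi_1}{2},
\end{equation}
where the integral is taken along $y=0$.

\begin{lemma}\label{lem:angle}
Let $Y^\pm$ be a null pair for some $\lambda<\lambda_*$. Then $Y^\pm(z)$ are eigenvectors of $X(z,\lambda)$, and $X(\cdot,\lambda)=0$ if and only if $\theta\in\pi\Z$.
\end{lemma}

\begin{proof}
In the basis $Y^+,Y^-$ the form $H_j$ has zero diagonal. By \eqref{form} and \eqref{circle}, its lower left entry is
\[
h_j=(Y^-)^*KY^+\big|_{s_j}=\lambda R_j^2\,(e^{i\varphi_j}-1)\,B^+\overline{B^-}\big|_{s_j}
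=2i\lambda R_j^2\sin(\varphi_j/2)\,e^{i\varphi_j/2}\,B^+\overline{B^-}\big|_{s_j}\neq0 .
\]
So in this basis $M$ is a non-zero multiple of $\diag(h_2/h_1,\overline{h_2/h_1})$. By \eqref{logder}, the first term of $\theta$ is the variation of $\arg(B^+/B^-)$ along $[s_1,s_2]$. Hence $\theta$ is an argument of $h_2/h_1$, and the lemma follows.
\end{proof}

\subsection{Null pairs near $-\infty$}
For $\lambda$ very negative, null solutions are found as the solutions that decay at one end of $S$.

\begin{lemma}\label{lem:large}
There is $\kappa_0>0$ with $-\kappa_0^2<\lambda_*$ such that, for $\lambda=-\kappa^2$ and $\kappa\ge\kappa_0$, there is a null pair depending continuously on $\kappa$. As $\kappa\to\infty$ it satisfies $r^+/r^-\to-1$ uniformly on $S$, and
\begin{equation}\label{asym}
\theta=2\ell\kappa+\frac{\varphi_2-\varphi_1}2+O(1/\kappa).
\end{equation}
If $q>0$, then moreover $\varphi_2-\varphi_1=O(1/\kappa)$.
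\end{lemma}

\begin{proof}
In terms of $p=A'/A$, system \eqref{lin} becomes $p'=\lambda+2\eta p-p^2$, with $B=pA/g'$. Put $p^\pm=\pm i\kappa+\eta+\varepsilon^\pm$ and $V:=\eta^2-\eta'$. Then the equation reads
\begin{equation}\label{eps}
(\varepsilon^\pm)'\pm2i\kappa\,\varepsilon^\pm=V-(\varepsilon^\pm)^2 .
\end{equation}
Consider the Banach space of bounded continuous functions on $S$ that are holomorphic in the interior. For large $\kappa$, the map
\[
\varepsilon\longmapsto\mp i\int_0^\infty e^{-2\kappa t}\,(V-\varepsilon^2)(z\pm it)\,dt
\]
is a contraction of its closed unit ball. The fixed point $\varepsilon^\pm$ solves \eqref{eps}, depends continuously on $\kappa$, and is $O(1/\kappa)$.

Let $A^\pm:=\exp\int_{s_1}^zp^\pm$ and $B^\pm:=p^\pm A^\pm/g'$. For large $\kappa$ these functions have no zeros, and $r^\pm=g'/p^\pm$ satisfy $r^+/r^-=-1+O(1/\kappa)$. In particular $Y^\pm$ are independent. Since $\partial_y\log|A^\pm|=\mp\kappa+O(1)$, we have $Y^\pm\to0$ as $y\to\pm\infty$. As \eqref{form} is constant along $\Gamma_j$, both solutions are null.

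We have $B^+/B^-=(p^+/p^-)(A^+/A^-)$ and $p^+-p^-=2i\kappa+O(1/\kappa)$. So the variation of $\arg(B^+/B^-)$ along $[s_1,s_2]$ is $2\ell\kappa+O(1/\kappa)$, which is \eqref{asym}.

Finally, let $q>0$. At $z=s_j$ we have $r^\pm/G=e^\omega/(d_jp^\pm)$, and therefore
\[
e^{i\varphi_j}=1-\frac{2i\,e^{\omega(s_j,0)}}{d_j\kappa}+O(\kappa^{-2}).
\]
By Lemma \ref{lem:signs}, $d_1d_2>0$. So either both $\varphi_j$ are $O(1/\kappa)$, or both are $2\pi-O(1/\kappa)$.
\end{proof}

Since $\theta$ is continuous and unbounded, Lemma \ref{lem:angle} shows that $X\not\equiv0$.

\subsection{Continuation of the null pairs}
Let $e(\lambda)$ be a scalar entire function with the same zeros as the matrix $X(z,\cdot)$, counted with multiplicity, and put $\xi:=X/e$. Then $\xi$ is traceless and never vanishes. It satisfies item (2) of Proposition \ref{pro:X}, so $\det\xi$ depends only on $\lambda$. By \eqref{growth} and Cauchy's formula on large circles that avoid the zeros of $e$, both $\xi$ and $\partial_\lambda\xi$ are bounded on $S\times Q$ for every compact $Q\subset\C$.

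For $\lambda\le-\kappa_0^2$, the vectors $Y^\pm$ of Lemma \ref{lem:large} are eigenvectors of $\xi$. This follows from Lemma \ref{lem:angle}, and from continuity at the zeros of $e$. A non-zero traceless diagonalizable matrix is invertible, so $\det\xi\neq0$ there. Let
\[
I=(-\infty,\lambda_0),\qquad -\kappa_0^2<\lambda_0\le\lambda_*,
\]
be the largest interval of this form on which $\det\xi\neq0$. Define
\[
m_-(\lambda):=\min_j\big|R_j-|d_j|\big|>0,\qquad m_+(\lambda):=\max_j\big(R_j+|d_j|\big).
\]

\begin{lemma}\label{lem:cont}
For every $\lambda\in I$, the eigenlines of $\xi$ are spanned by a null pair. The quotients $r^\pm$ depend continuously on $\lambda$, agree with those of Lemma \ref{lem:large} for $\lambda\le-\kappa_0^2$, and satisfy
\begin{equation}\label{rbound}
m_-(\lambda)\le|r^\pm|\le m_+(\lambda)\qquad\text{on }S .
\end{equation}
\end{lemma}

\begin{proof}
Choose a real analytic branch of $\sqrt{-\det\xi}$ on $I$. The projections onto the eigenlines are
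\[
\mathcal P^\pm=\frac12\Big({\rm Id}\pm\frac{\xi}{\sqrt{-\det\xi}}\Big).
\]
By item (2) of Proposition \ref{pro:X}, the image of $\mathcal P^\pm$ is spanned by a solution $Y^\pm$ of \eqref{lin}. We choose the branch so that the labels agree with those of Lemma \ref{lem:large}. The identities $(\mathcal P^\pm)^*H_j\mathcal P^\pm=0$ hold for $\lambda\le-\kappa_0^2$, and hence on all of $I$ by analyticity. So $Y^\pm$ are null. By \eqref{circle}, the inequalities \eqref{rbound} hold on $\partial S$.

A priori $r^\pm$ take values in the Riemann sphere. The projections $\mathcal P^\pm$ are locally Lipschitz in $\lambda$, uniformly in $z\in S$. So the same is true for $r^\pm$, in the spherical metric.

Let $I'\subset I$ be the set of $\lambda$ for which \eqref{rbound} holds on all of $S$. It is closed in $I$. By the maximum principle for bounded holomorphic functions on a strip, $\lambda\in I'$ as soon as $r^\pm$ and $1/r^\pm$ are bounded on $S$. This condition holds for $\lambda$ near $-\infty$, where $r^\pm=g'/p^\pm$. It is also an open condition, by the uniform continuity just noted. Hence $I'=I$. Since $A^\pm$ and $B^\pm$ have no common zeros, \eqref{rbound} shows that they have no zeros at all.
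\end{proof}

Thus $\theta$ is a continuous function on $I$. We now study it at the right endpoint.

\begin{lemma}\label{lem:end}
As $\lambda\to\lambda_0^-$ we have $\limsup|\theta|\le\pi$. If $q<0$, then $\theta\to0$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{merge}
\lambda(r^+-r^-)\to0\quad\text{and}\quad\frac1{r^+}-\frac1{r^-}\to0,\qquad\text{uniformly on }[s_1,s_2].
\end{equation}
If $\lambda_0=0$, then both $m_\pm(\lambda)$ are asymptotic to $|2q/\lambda|^{1/2}$, and \eqref{merge} follows from \eqref{rbound}.

Suppose $\lambda_0<0$. If $\det\xi(\lambda_0)=0$, then $\xi(s_1,\lambda_0)$ is nilpotent and non-zero, so both eigenlines at $z=s_1$ converge to its kernel. Otherwise $\lambda_0=\lambda_*$ and $q>0$. Then $R_j\to0$ for some $j$, and $r^\pm(s_j)\to-G(s_j)$ by \eqref{circle}. In both cases the two eigenlines have a common limit at one point of $[s_1,s_2]$. By continuous dependence for \eqref{lin}, they have a common uniform limit on the whole segment. Since $m_\pm$ have finite positive limits at $\lambda_0$, we obtain \eqref{merge}.

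By \eqref{theta} and \eqref{merge}, $\theta=(\varphi_2-\varphi_1)/2+o(1)$. This proves the first assertion.

Now let $q<0$. Then $R_j>|d_j|$, so the circle $t\mapsto-G(s_j)+R_je^{it}$ surrounds the origin. Along it, the continuous argument $t+\Arg\big(1-G(s_j)e^{-it}/R_j\big)$ is strictly increasing, and it gains $2\pi$ in one turn. Therefore
\begin{equation}\label{psij}
\psi_j:=\varphi_j+\Big[\Arg\Big(1-\frac{G}{r^++G}\Big)-\Arg\Big(1-\frac{G}{r^-+G}\Big)\Big]_{z=s_j}
\end{equation}
is an argument of $r^+/r^-$ at $s_j$. It lies in $(0,2\pi)$ and is continuous on $I$.

By Lemma \ref{lem:cont}, $r^+/r^-$ has a continuous argument $\psi(x,\lambda)$ on $[s_1,s_2]\times I$. By Lemma \ref{lem:large} we may choose it so that $\psi\to\pi$ uniformly as $\lambda\to-\infty$. Then $\psi(s_j,\lambda)=\psi_j$ near $-\infty$, and hence on all of $I$, for both $j$. So \eqref{logder} and \eqref{merge} give
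\[
\psi_2-\psi_1=\im\int_{s_1}^{s_2}\Big(g'\Big(\frac1{r^+}-\frac1{r^-}\Big)-\frac{\lambda(r^+-r^-)}{g'}\Big)dx\longrightarrow0 .
\]
Finally, the bracket in \eqref{psij} tends to $0$. If $\lambda_0=0$, this is because $|d_j|/R_j\to0$. If $\lambda_0<0$, it is because $r^+-r^-\to0$ while $R_j$ tends to a limit larger than $|d_j|$. Thus $\varphi_2-\varphi_1\to0$, and so $\theta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:zeros}}
We have already seen that $X\not\equiv0$. The function $\theta$ is continuous on $I$ and tends to $+\infty$ as $\lambda\to-\infty$. By Lemma \ref{lem:end}, for each $n\ge2$ we can choose $-\kappa_n^2\in I$ with
\[
\theta(-\kappa_n^2)=n\pi\quad\text{if }q>0,\qquad\qquad\theta(-\kappa_n^2)=(n-1)\pi\quad\text{if }q<0 .
\]
These points are distinct, and they are zeros of $X$ by Lemma \ref{lem:angle}. Since $\theta$ is bounded on bounded subsets of $I$, we have $\kappa_n\to\infty$. Now \eqref{kn} follows from \eqref{asym}, using $\varphi_2-\varphi_1=O(1/\kappa)$ if $q>0$, and $|\varphi_2-\varphi_1|<2\pi$ if $q<0$. \qed

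\section{The spectral genus: proof of Theorem \ref{th:genus}}\label{sec:genus}

We now remove from $X$ the zeros found above, and read off the equations satisfied by what remains.

\subsection{A polynomial Killing field}
Define
\[
\Pi(\lambda):=\prod_{n\ge2}\Big(1+\frac{\lambda}{\kappa_n^2}\Big),\qquad\Xi:=\frac X\Pi .
\]
By Proposition \ref{pro:zeros}, $\Xi$ is entire in $\lambda$ and not identically zero. Since $\Pi$ is real on $\R$, items (1)--(3) of Proposition \ref{pro:X} hold for $\Xi$.

\begin{lemma}\label{lem:poly}
There are polynomials $E,F,J$ in $\lambda$ of degree at most one, with coefficients holomorphic on $S$, such that
\[
\Xi=\begin{pmatrix}E&F\\ \lambda J&-E\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
Let $t_n:=n\pi/(2\ell)$. By \eqref{kn}, $\kappa_n^2\le(1+\epsilon_n)t_n^2$ with $\epsilon_n=C'/n^2$, $C'>0$. If $\re\lambda\ge0$, then $|1+a\lambda|$ is non-decreasing in $a>0$. Hence
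\[
\Big|1+\frac\lambda{\kappa_n^2}\Big|\ge\frac1{1+\epsilon_n}\Big|1+\epsilon_n+\frac\lambda{t_n^2}\Big|\ge\frac1{1+\epsilon_n}\Big|1+\frac\lambda{t_n^2}\Big| .
\]
The product of the factors $1+\epsilon_n$ converges, and $\prod_{n\ge1}(1+k^2/t_n^2)=\sinh(2\ell k)/(2\ell k)$. So there is $c>0$ with
\[
|\Pi(k^2)|\ge c\,|k|^{-3}e^{2\ell|\re k|}\qquad\text{for }\re k^2\ge0,\ |k|\ge1 .
\]
By \eqref{growth}, in the half-plane $\re\lambda\ge0$ we get
\begin{equation}\label{polybound}
\Xi_{11}=O(|\lambda|^{3/2}),\qquad\Xi_{12}=O(|\lambda|),\qquad\Xi_{21}=O(|\lambda|^2)\qquad\text{as }|\lambda|\to\infty .
\end{equation}
Each entry of $\Xi$ is an entire quotient of entire functions of order at most $1/2$, so it has order at most $1/2$. Divide each entry by the corresponding power of $1-\lambda$ and apply the Phragm\'en--Lindel\"of principle in $\re\lambda\le0$. This extends \eqref{polybound} to the whole plane. So the three entries are polynomials of degrees at most $1$, $1$ and $2$. Since $\Xi_{21}(z,0)=0$, the lemma follows.
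\end{proof}

\subsection{The reduced system}
The next statement contains Theorem \ref{th:genus}, together with boundary relations that are needed in Section \ref{sec:class}.

\begin{proposition}\label{pro:system}
Assume that $\eta$ is not constant. Then there exist $\sigma\in\R$ and holomorphic functions $\mu,\hat\mu$ on $S$ such that
\begin{equation}\label{system}
\eta'=\hat\mu-\mu,\qquad\mu'=2\sigma-2\eta\mu,\qquad\hat\mu'=-2\sigma+2\eta\hat\mu .
\end{equation}
The polynomial
\begin{equation}\label{D}
\begin{aligned}
D(\lambda)&:=(\sigma-\lambda\eta)^2+\lambda(\lambda-\mu)(\lambda-\hat\mu)\\
&\phantom{:}=\lambda^3+(\eta^2-\mu-\hat\mu)\lambda^2+(\mu\hat\mu-2\sigma\eta)\lambda+\sigma^2
\end{aligned}
\end{equation}
has constant real coefficients, and
\begin{equation}\label{bcmu}
d_j\,e^{\omega}\im\mu=-2q\im\eta,\qquad d_j\,e^{-\omega}\im\hat\mu=-\im\eta\qquad\text{on }\Gamma_j .
\end{equation}
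\end{proposition}

\begin{proof}
The equation $\Xi'=[U,\Xi]$ reads
\begin{equation}\label{EFJ}
E'=\lambda\Big(g'J-\frac F{g'}\Big),\qquad F'=-2g'E,\qquad J'=\frac{2E}{g'} .
\end{equation}
Let $m\in\{0,1\}$ be the largest degree among $E,F,J$, and let $E_m,F_m,J_m$ be their coefficients of $\lambda^m$. The first equation shows that $E|_{\lambda=0}$ is constant and that $g'J_m=F_m/g'=:c$. The other two give $c'+2\eta c=-2E_m$ and $c'-2\eta c=2E_m$. So $c$ is constant and $E_m=-c\eta$. By the choice of $m$, $c\neq0$. Since $\eta$ is not constant, $m=1$.

For real $\lambda$, the diagonal entries
\begin{equation}\label{diag}
(K\Xi)_{11}=\lambda E+\lambda^2GJ,\qquad(K\Xi)_{22}=\lambda\bar GF+2qE
\end{equation}
are real on $\Gamma_j$. The coefficient of $\lambda^2$ in the second one is $c\,d_je^\omega$, so $c\in\R$ by Lemma \ref{lem:signs}. After dividing $\Xi$ by $c$, we can write
\[
E=\sigma-\lambda\eta,\qquad F=g'(\lambda-\mu),\qquad J=(\lambda-\hat\mu)/g',
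\]
with $\sigma$ constant. Then \eqref{EFJ} becomes \eqref{system}, and the reality of \eqref{diag} gives $\sigma\in\R$ and \eqref{bcmu}. Finally, $D=-\det\Xi$ does not depend on $z$. It is real for real $\lambda$, because $\det(K\Xi)$ and $\det K=-\lambda(2q+\lambda d_1^2)$ are real on $\Gamma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:genus}]
If $\eta$ is constant, then it is real because $\omega$ is bounded, and \eqref{mkdv} is trivial. Otherwise let $c_2:=\eta^2-\mu-\hat\mu\in\R$. By \eqref{system},
\[
\eta''=-4\sigma+2\eta(\mu+\hat\mu)=2\eta^3-2c_2\eta-4\sigma .\qedhere
\]
\end{proof}

\section{Ring domains: proof of Theorem \ref{th:main}}\label{sec:class}

Equation \eqref{mkdv} has many solutions that do not appear in Theorem \ref{th:cfm}, for instance degenerate ones and those with a rhombic period lattice. In this section we show that the boundary conditions and embeddedness exclude all of them.

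\subsection{The domains of Cerezo, Fern\'andez and Mira}\label{sec:family}
We first state the facts that we take from \cite{CFM}. The parameter called $\eta$ there is called $\chi$ here. For $\chi>0$ and $\tau\in(0,1)$ let
\[
P_{\chi,\tau}(t):=\Big(1-\frac{\chi t}2\Big)\Big(1-\frac{\chi\tau^2t}2\Big)\Big(1+\frac t{2\chi}\Big).
\]
This is $-p/4$ in the notation of \cite[Section 4.1]{CFM}. Fix $n\ge2$ and $\tau\in(0,1)$.

\begin{enumerate}
\item[(F1)] \cite[Lemma 4.7]{CFM}. There is a unique $\chi>0$ such that
\begin{equation}\label{per}
\int_{2/\chi}^{2/(\chi\tau^2)}\frac{dt}{t\sqrt{-P_{\chi,\tau}(t)}}=\frac\pi n .
\end{equation}
It depends analytically on $\tau$, and $\chi<\tan\frac\pi{2n}\le1$.

\item[(F2)] \cite[Lemma 4.1 and its proof]{CFM}. Let $\delta=(\chi^2\tau^2-\tau^2-1)/4$, and let $\alpha(x),\beta(x)$ solve
\[
\alpha''=(\delta-2\alpha\beta)\alpha,\qquad\beta''=(\delta-2\alpha\beta)\beta,
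\]
with $\alpha(0)=0$, $\beta(0)=2$, $\alpha'(0)=\chi\tau^2/8$ and $\beta'(0)=(\chi^2\tau^2+\chi^2-1)/(2\chi)$. Then $W:=\alpha'\beta-\alpha\beta'$ is a positive constant. The product $\varrho:=\alpha\beta$ oscillates periodically between $-\tau^2/4$ and $\chi^2\tau^2/4$, and
\begin{equation}\label{rho}
\varrho'^2=4\Big(\frac{\chi^2\tau^2}4-\varrho\Big)\Big(\varrho+\frac{\tau^2}4\Big)\Big(\varrho+\frac14\Big).
\end{equation}
It has consecutive zeros $x_b^-<0<x_b^+<x_a^+$, with $\beta(x_b^\pm)=0$ and $\alpha(x_a^+)=0$. Moreover, $\alpha<0$ on $[x_b^-,0)$ and $\alpha>0$ on $(0,x_a^+)$, while $\beta>0$ on $(x_b^-,x_b^+)$ and $\beta<0$ on $(x_b^+,x_a^+]$.

\item[(F3)] \cite[Lemmas 4.2 and 4.6 and their proofs]{CFM}. Let $Z(y)$ be the non-constant analytic solution of $Z_y^2=-P_{\chi,\tau}(Z)$ with $Z(0)=2/\chi$. Then
\[
g_{n,\tau}(iy):=-\exp\Big(-i\int_0^y\frac{dt}{Z(t)}\Big)
\]
extends holomorphically to $(x_b^-,x_a^+)\times\R$ with non-vanishing derivative. The function $\omega=\log|g_{n,\tau}'|$ satisfies
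\begin{equation}\label{foli}
2\omega_x=-\alpha e^{-\omega}-\beta e^{\omega},\qquad
|\nabla\omega|^2=2\alpha\beta-\delta-\alpha'e^{-\omega}+\beta'e^{\omega}.
\end{equation}

\item[(F4)] \cite[Lemma 5.3, Theorems 5.4 and 6.5]{CFM}. The function $\beta/\alpha$ decreases from $0$ to $-\infty$ on each of $(x_b^-,0)$ and $(x_b^+,x_a^+)$. For $s$ in the first interval, let $s^*$ be the point of the second one where $\beta/\alpha$ takes the same value. The restriction of $g_{n,\tau}$ to $[s,s^*]\times\R$ defines an immersed Serrin ring domain $\Omega^n_{(s,\tau)}$. It is embedded if and only if $(s,\tau)\in\mathcal W_0^n$.
\end{enumerate}

In the rest of this section, $\Omega$ is a non-radial Serrin ring domain, $u$ is a solution of \eqref{serrin} on it, and $(g,f)$ is the Serrin strip of Lemma \ref{lem:ring}. Since $g(\Gamma_1)$ is the exterior boundary, the curves $y\mapsto g(x+iy)$, $y\in[0,T]$, are Jordan curves with clockwise orientation. Thus
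\begin{equation}\label{turn}
\int_0^T\omega_x(x,y)\,dy=-2\pi\qquad\text{for all }x\in[s_1,s_2].
\end{equation}
If $\eta$ were constant, it would be real, and non-zero by \eqref{turn}. Then $g=C_1e^{2\eta z}+C_2$, and $\Omega$ would be radial. So Proposition \ref{pro:system} applies. By \eqref{system},
\begin{equation}\label{gmu}
(g'\mu)'=2\sigma g' .
\end{equation}

\subsection{The center of the domain}
We first rule out $\sigma=0$ by a balancing argument.

\begin{lemma}\label{lem:sigma}
$\sigma\neq0$.
\end{lemma}

\begin{proof}
Suppose $\sigma=0$. By \eqref{gmu}, $\mu=c/g'$ for some $c\in\C$. Choose $j$ with $d_j\ne0$. Since $\im\eta=-\omega_y/2$, the first equation of \eqref{bcmu} gives, on $\Gamma_j$,
\[
q\,(e^\omega)_y=d_j\im(c\,\overline{g'})=d_j\,\partial_y\re(\bar c\,g).
\]
So $e^\omega=L\circ g$ on $\Gamma_j$, where $L(\zeta)=(d_j/q)\re(\bar c\,\zeta)+{\rm const}$. The affine function $L$ is positive on $\partial_j\Omega$, and hence on the compact region $\mathcal R$ bounded by this curve. By \eqref{bc}, the curvature of $\partial_j\Omega$ is
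\[
e^{-\omega}\omega_x=-\frac{1+2qL^{-2}}{d_j}.
\]
On a closed curve, the unit normal $\mathbf n$ and the curvature vector both have zero integral with respect to arc length. Taking $\mathbf n$ exterior to $\mathcal R$, we get
\[
0=\int_{\partial\mathcal R}L^{-2}\,\mathbf n=-2\,\nabla L\int_{\mathcal R}L^{-3}.
\]
Thus $c=0$ and $\mu\equiv0$. By \eqref{bcmu}, $\eta$ is real on $\partial S$. So $\eta$ is constant, a contradiction.
\end{proof}

By \eqref{gmu} and Lemma \ref{lem:sigma}, after a translation of $\Omega$ we have
\begin{equation}\label{center}
g'\mu=2\sigma g .
\end{equation}

\subsection{A circle in the domain}
The next lemma adapts a monotonicity argument from \cite[Section 3.2]{CFM}.

\begin{lemma}\label{lem:circle}
There is $x_0\in[s_1,s_2]$ such that $\mu$ is real on the line $x=x_0$.
\end{lemma}

\begin{proof}
In this proof the subscripts $1$ and $2$ on $\eta,\mu,\hat\mu$ denote real and imaginary parts. Since the coefficients of \eqref{D} are real,
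\begin{equation}\label{imag}
2\eta_1\eta_2=\mu_2+\hat\mu_2,\qquad2\sigma\eta_2=\mu_1\hat\mu_2+\mu_2\hat\mu_1 .
\end{equation}
Put $\mathsf a:=e^\omega\mu_2$ and $\mathsf b:=e^{-\omega}\hat\mu_2$. From \eqref{omeeta} and \eqref{system} we compute
\[
\mathsf a_x=-2e^\omega\eta_2\mu_1,\qquad\mathsf b_x=2e^{-\omega}\eta_2\hat\mu_1,\qquad\mathsf a_y=2e^\omega(\sigma-\eta_1\mu_1),\qquad(\eta_2)_y=\hat\mu_1-\mu_1 .
\]
Together with \eqref{imag}, this gives
\begin{equation}\label{wronsk}
\mathsf a\,\mathsf b_x-\mathsf a_x\mathsf b=4\sigma\eta_2^2,\qquad\mathsf a_y\,\eta_2-\mathsf a\,(\eta_2)_y=0 .
\end{equation}
Moreover, $\mathsf a=2q\,\mathsf b$ on each $\Gamma_j$. If $d_j\ne0$, this follows from \eqref{bcmu}. If $d_j=0$, then $e^{2\omega}=-2q$ and $\eta_2=0$ on $\Gamma_j$ by \eqref{bc}. So $\mu_2=-\hat\mu_2$ there by \eqref{imag}, and the relation holds again.

Choose $y_0$ such that $\eta_2(\cdot,y_0)\not\equiv0$. Suppose that $\mathsf a(\cdot,y_0)$ has no zeros in $[s_1,s_2]$. By \eqref{wronsk} and Lemma \ref{lem:sigma}, $\mathsf b/\mathsf a$ is then monotone and non-constant on this segment. But it equals $1/(2q)$ at both endpoints. So $\mathsf a(x_0,y_0)=0$ for some $x_0$.

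We claim that $\eta_2(x_0,y_0)\neq0$. Otherwise $\eta,\mu,\hat\mu$ would all be real at that point, by \eqref{imag}. System \eqref{system} has real coefficients, so they would be real along $y=y_0$, against the choice of $y_0$.

The second identity in \eqref{wronsk} now shows that $\mathsf a(x_0,y)=0$ for $y$ near $y_0$. Solutions of \eqref{system} are real analytic along vertical lines, so $\mu_2(x_0,\cdot)\equiv0$.
\end{proof}

\subsection{Identification of the developing map}
After a translation of $z$ we may assume $x_0=0$.

\begin{lemma}\label{lem:ident}
After a similarity of $\Omega$ and a change $z\mapsto\rho z+iy_1$, with $\rho>0$ and $y_1\in\R$, we have $g=g_{n,\tau}$ on the imaginary axis, for some $n\ge2$ and $\tau\in(0,1)$.
\end{lemma}

\begin{proof}
Let $\phi:=-g/g'$. By \eqref{center}, $\phi=-\mu/(2\sigma)$, so $Z(y):=\phi(iy)$ is real. Hence $\partial_y|g|^2=2\re(ig'\bar g)=0$ along $x=0$. So $g(iy)$ runs clockwise along a circle centered at the origin, once in each period $T$. Its angular speed is $1/Z$, and therefore
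\begin{equation}\label{once}
Z>0,\qquad\int_0^T\frac{dy}{Z}=2\pi .
\end{equation}
By \eqref{system} and \eqref{D}, $\mu'^2=4(\sigma-\eta\mu)^2=4D(\mu)$. Thus
\[
Z_y^2=-P(Z),\qquad P(t):=\sigma^{-2}D(-2\sigma t),
\]
where $P$ is a real cubic with $P(0)=1$. The function $Z$ is analytic and periodic. It is not constant, because $\eta$ is not. So its extreme values $0<t_1<t_2$ are simple roots of $P$, and $P<0$ between them. We can then write
\[
P(t)=(1-t/t_1)(1-t/t_2)(1+ct),\qquad c\neq0,\quad1+ct>0\ \text{ on }[t_1,t_2].
\]
Let $T$ be $n$ times the least period of $Z$, where $n\ge1$. Then \eqref{once} becomes
\begin{equation}\label{per2}
\frac\pi n=\int_{t_1}^{t_2}\frac{dt}{t\sqrt{-P(t)}}=\int_{t_1}^{t_2}\frac1{\sqrt{1+ct}}\cdot\frac{\sqrt{t_1t_2}\,dt}{t\sqrt{(t-t_1)(t_2-t)}} .
\end{equation}
Without the factor $(1+ct)^{-1/2}$, the last integral equals $\pi$. So $c<0$ is impossible. Hence $c>0$, and then $n\ge2$.

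Set $\tau:=\sqrt{t_1/t_2}$ and $\chi:=(ct_1)^{-1/2}$. Replacing $g(z)$ by $g(\rho z)$ changes $(t_1,t_2,c)$ into $(t_1/\rho,t_2/\rho,c\rho)$, and preserves $\tau$, $\chi$ and \eqref{per2}. We choose $\rho$ so that $t_1=2/\chi$. Then $P=P_{\chi,\tau}$, and \eqref{per2} is \eqref{per}. A vertical translation of $z$ gives $Z(0)=2/\chi$. A rotation and a dilation of $\Omega$ give $g(0)=-1$. Now $g(iy)=g_{n,\tau}(iy)$ by (F1) and (F3).
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Normalize $\Omega$ and $g$ as in Lemma \ref{lem:ident}, and rescale $u$ accordingly. We keep the notation $s_j,q,d_j$ for the normalized strip, so $s_1\le0\le s_2$. By unique continuation, $g=g_{n,\tau}$ on $S\cap\{x_b^-<x<x_a^+\}$.

Suppose that $x_b^-$ or $x_a^+$ lies in $[s_1,s_2]$. By continuity, the first equation of \eqref{foli} holds for $g$ along the corresponding vertical line. There $\alpha\le0$ and $\beta\le0$ by (F2). So $\omega_x\ge0$ on that line, which contradicts \eqref{turn}. Hence $[s_1,s_2]\subset(x_b^-,x_a^+)$, and $g=g_{n,\tau}$ on $S$.

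The first equation of \eqref{foli} is an ordinary differential equation in $x$ whose coefficients do not depend on $y$. Since $\omega(0,y)=-\log Z(y)$ is not constant, $\omega$ is not constant on any vertical line. So $e^\omega$ and $e^{-\omega}$ are linearly independent on $\Gamma_j$. Comparing \eqref{bc} with \eqref{foli}, we find
\begin{equation}\label{dj}
d_j\,\alpha(s_j)=4q,\qquad d_j\,\beta(s_j)=2,\qquad j=1,2 .
\end{equation}
In particular $\alpha(s_j)\ne0$, so $s_1<0<s_2$. Also, $\beta/\alpha$ takes the same value $1/(2q)$ at $s_1$ and at $s_2$. This value is negative, since $s_1\in(x_b^-,0)$. Therefore $s_2\in(x_b^+,x_a^+)$ and $s_2=s_1^*$. This means that $\Omega=\Omega^n_{(s_1,\tau)}$. Since $\Omega$ is embedded, $(s_1,\tau)\in\mathcal W_0^n$ by (F4).

Finally, \eqref{dj} gives $b_1=-2/\beta(s_1)<0$ and $b_2=2/\beta(s_2)<0$. The derivation of \eqref{dj} applies, with the same $g$, to any other solution of \eqref{serrin} on $\Omega$. So any two solutions have the same Neumann data, and they differ by a constant. \qed

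\section{Equal Dirichlet data: proof of Corollary \ref{cor:dir}}\label{sec:dir}

Fix $n\ge2$ and $\tau\in(0,1)$, and use the notation of Section \ref{sec:family}. By (F4), the pairs $(s,s^*)$ are parametrized analytically by the common value $t\in(-\infty,0)$ of $\beta/\alpha$. The function $\gamma:=\alpha-\beta/t$ vanishes at $s$ and $s^*$, and satisfies
\[
\gamma''=(\delta-2\alpha\beta)\gamma,\qquad\gamma'\beta-\gamma\beta'=W .
\]
Since $\omega$ is harmonic, \eqref{foli} gives
\[
\Delta(\gamma e^\omega)=e^\omega\big(\gamma''+2\gamma'\omega_x+\gamma|\nabla\omega|^2\big)=-(\alpha\gamma)'-We^{2\omega}.
\]
Therefore
\[
v:=\frac2W\Big(\gamma e^\omega+\int_0^x\alpha\gamma\Big)
\]
solves $\Delta v+2e^{2\omega}=0$. On each of the lines $x=s$ and $x=s^*$ it is constant and satisfies $v_x=2e^\omega/\beta$. By \eqref{dj}, $v=u\circ g_{n,\tau}$ up to an additive constant. Consequently
\[
a_2-a_1=\frac{2}{Wt}\,\Psi(t),\qquad\Psi(t):=\int_s^{s^*}(t\alpha^2-\alpha\beta)\,dx .
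\]
The integrand vanishes at both endpoints, so $\Psi'(t)=\int_s^{s^*}\alpha^2\,dx>0$.

As $t\to-\infty$ we have $(s,s^*)\to(0,x_a^+)$, and so $\Psi\to-\infty$. As $t\to0$ we have $(s,s^*)\to(x_b^-,x_b^+)$, and so $\Psi\to-\int_{x_b^-}^{x_b^+}\varrho\,dx$. The interval $[x_b^-,x_b^+]$ is a full period of $\varrho$. Write $\varrho_-=-\tau^2/4$ and $\varrho_+=\chi^2\tau^2/4$, and note that $\varrho/\sqrt{\varrho+1/4}\le2\varrho$ whenever $\varrho>-1/4$. Then \eqref{rho} and (F1) give
\[
\int_{x_b^-}^{x_b^+}\varrho\,dx=\int_{\varrho_-}^{\varrho_+}\frac{\varrho\,d\varrho}{\sqrt{(\varrho_+-\varrho)(\varrho-\varrho_-)(\varrho+1/4)}}\le\pi(\varrho_-+\varrho_+)=\frac{\pi\tau^2}4(\chi^2-1)<0 .
\]
Hence $\Psi$ has exactly one zero, and this zero is simple. It defines $\mathfrak z_n(\tau)$, which is analytic in $\tau$ by the implicit function theorem. The last assertion of the corollary follows from Theorem \ref{th:main}. \qed

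\section{Final remarks and open problems}\label{sec:final}

Constant mean curvature tori in $\R^3$ are of finite type, by the theorem of Pinkall and Sterling \cite{PS}, and item (2) of Theorem \ref{th:cfm} is modelled on that result. Theorem \ref{th:genus} shows that for Serrin's problem the corresponding list of levels stops at the elliptic one. We close with three questions that are not settled here.

\begin{enumerate}
\item Corollary \ref{cor:dir} places all non-radial ring domains with zero Dirichlet data on the curves $s=\mathfrak z_n(\tau)$. We have not proved that every point of these curves gives an embedded domain. Is $(\mathfrak z_n(\tau),\tau)\in\mathcal W_0^n$ for all $\tau\in(0,1)$?

\item Finiteness of the spectral genus is proved in \cite{CFM} for the larger class of capillary ring domains. For these, the ratio of the coefficients of $e^{-\omega}$ and $e^{\omega}$ in \eqref{bc} may depend on $j$. The equality of the two ratios was used in Proposition \ref{pro:X} and in Section \ref{sec:zeros}. What is the largest spectral genus of a capillary ring domain?

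\item If $\partial\Omega$ has three or more components, the quadratic differential $u_{\zeta\zeta}\,d\zeta^2$ has zeros, and no strip coordinate is available. Can the solutions of \eqref{serrin} on such domains be classified?
\end{enumerate}

\end{document}
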